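\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Cstar}{\ensuremath{\mathrm C^*}}
\newcommand{\Cred}{\mathrm C^*_{\mathrm{red}}}
\newcommand{\cont}{\mathrm C}
\newcommand{\Cru}{\mathrm C_{\mathrm b}^{\mathrm{ru}}}
\newcommand{\Ltwo}{\mathrm L^2}
\newcommand{\fb}{\partial_F}
\newcommand{\bs}{\backslash}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
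\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wr}{Wr}

\title{\textbf{Confined amenable closed subgroups:\\ \Cstar-simplicity is independent of freeness\\ on the Furstenberg boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{0.85\linewidth}
\textbf{Abstract}.
A non-trivial locally compact group with a cocompact amenable closed subgroup is not \Cstar-simple. We show that ``cocompact'' can be weakened to ``confined'' for regionally SIN groups, but not in general: there is a unimodular \Cstar-simple group with a confined compact open subgroup. We also construct groups, one of them compactly generated, which act freely on their Furstenberg boundary and are not \Cstar-simple. This disproves a conjecture of Caprace, Kalantar and Monod. Both implications of the Kalantar--Kennedy characterisation of \Cstar-simplicity therefore fail for locally compact groups.
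\end{minipage}
\end{center}

\section{Introduction}

A locally compact group $G$ is \Cstar-simple if its reduced group \Cstar-algebra $\Cred(G)$ is simple. A discrete group has this property if and only if it acts freely on its Furstenberg boundary $\fb G$ \cite{KK,BKKO}, and if and only if it has no confined amenable subgroup \cite{Ken}. Here a closed subgroup is \emph{confined} if some compact subset of $G \setminus \{e\}$ meets all of its conjugates. For non-discrete groups, Raum proved that \Cstar-simplicity forces total disconnectedness \cite[Theorem A]{R1}, and that a non-trivial unimodular second countable group with a cocompact amenable closed subgroup is not \Cstar-simple \cite{R2}.

A cocompact closed subgroup of a non-compact group is confined. So the strongest form of Raum's theorem one could hope for says that every confined amenable closed subgroup obstructs \Cstar-simplicity, and that there is no other obstruction. In dynamical terms, this asks whether \Cstar-simplicity is always equivalent to freeness of $G \curvearrowright \fb G$. The question is discussed in \cite[Section 6]{CKM} and recorded as open in \cite{LT}. In this article we settle both of its directions.

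We begin with the positive result. A totally disconnected locally compact group is called \emph{regionally SIN} if each of its compactly generated open subgroups has a neighbourhood basis of the identity consisting of compact open normal subgroups. This class contains the discrete groups and the first non-discrete \Cstar-simple groups, found by Suzuki \cite{Suz}.

\begin{thmstar}\label{thm:A}
Let $G$ be a non-trivial locally compact group. Then $\Cred(G)$ is not simple in each of the following cases.
\begin{itemize}
\item[(i)] $G$ contains a cocompact amenable closed subgroup.
\item[(ii)] $G$ is regionally SIN and contains a confined amenable closed subgroup.
\end{itemize}
In particular, a \Cstar-simple regionally SIN group acts freely on its Furstenberg boundary.
\end{thmstar}

Part (i) removes unimodularity and second countability from Raum's theorem. It is a short consequence of the known fact, used for instance in \cite{CKM}, that the quasi-regular representation of a cocompact subgroup generates compact operators. The new statement is part (ii). Our first main theorem shows that its hypothesis on $G$ cannot be dropped.

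\begin{thmstar}\label{thm:B}
There is a unimodular totally disconnected locally compact second countable group $G$ which is \Cstar-simple and contains a confined compact open subgroup. Every point of every $G$-boundary has a non-trivial stabiliser, and $\cont(\fb G) \rtimes_r G$ is not simple.
\end{thmstar}

The last assertion contradicts \cite[Theorem 5.2]{R2}, according to which simplicity of $\Cred(G)$ implies simplicity of $\cont(\fb G) \rtimes_r G$ for unimodular second countable groups. We comment on this in Remark \ref{rem:raum}. The main theorem of \cite{R2} remains true by Theorem \ref{thm:A}.

In the opposite direction, Caprace, Kalantar and Monod conjectured that a second countable locally compact group is \Cstar-simple whenever some point of its Furstenberg boundary has trivial stabiliser \cite[Conjecture 6.1]{CKM}. Le Boudec and Tsankov showed that this hypothesis is equivalent to freeness \cite{LT}. For totally disconnected groups, Arimoto proved that it implies simplicity of $\cont(\fb G) \rtimes_r G$ \cite{Ari}. Our second main theorem disproves the conjecture, and also the converse to \cite[Theorem 5.2]{R2} anticipated in \cite[Remark 5.3]{R2}.

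\begin{thmstar}\label{thm:C}
There is a totally disconnected locally compact second countable group $G$ which acts freely on $\fb G$ and has no confined amenable closed subgroup, but is not \Cstar-simple. It can be chosen unimodular and regionally SIN. Alternatively, it can be chosen compactly generated.
\end{thmstar}

The group we construct for Theorem \ref{thm:B} is not compactly generated, and we leave the following question open.

\begin{problem}
Is there a compactly generated \Cstar-simple group with a confined amenable closed subgroup?
\end{problem}

We close the introduction with an outline of the proofs. For Theorem \ref{thm:A}(ii) we count how many cosets from a fixed finite list an amenable subgroup meets. The boundary technique of \cite{KK,BKKO}, applied to discrete subquotients, shows that in a \Cstar-simple group this count could always be raised. Both counterexamples are increasing unions of open subgroups with shrinking compact normal subgroups, a scheme taken from \cite{Suz}. For Theorem \ref{thm:B} we iterate a variant of the universal groups acting on trees of Burger--Mozes \cite{BM} and Smith \cite{Smi}, and we use Powers averaging \cite{Pow} in a corner, as in \cite{R1}. The main new point is that at each stage every unitary representation has a vector fixed by some compact confined subgroup. For Theorem \ref{thm:C} we find a character of an open amenable subgroup which is non-trivial on its intersection with every conjugate of a fixed compact open subgroup.

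\section{Preliminaries}

\subsection{Group C*-algebras}

Representations are unitary and continuous, and ideals are closed and two-sided. A representation of $G$ is \emph{tempered} if it is weakly contained in the left-regular representation $\lambda_G$. Representations induced from amenable closed subgroups are tempered. If $G$ is \Cstar-simple, every non-zero tempered representation is faithful on $\Cred(G)$, so it weakly contains $\lambda_G$.

\textit{Averaging projections}. We write $u_g$ for the canonical unitary multipliers of $\Cred(G)$. For a compact subgroup $K \leq G$, we put $p_K = \int_K u_k \, \mathrm dk$, using the Haar probability measure. In every representation, $p_K$ projects onto the $K$-fixed vectors. If $K$ is open, then $0 \neq p_K \in \Cred(G)$. If $K$ is normal, then $p_K \Cred(G) \cong \Cred(G/K)$. For an open subgroup $M \leq G$ we have $\Cred(M) \subset \Cred(G)$.

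\textit{Smooth vectors}. A vector is smooth if its stabiliser is open. If $G$ is totally disconnected, smooth vectors are dense in every representation. They are preserved by $p_K$ for each compact $K \leq G$, since $K$ normalises arbitrarily small compact open subgroups.

\subsection{Relative amenability}

A closed subgroup $H \leq G$ is \emph{relatively amenable} if it fixes a point in every non-empty compact convex $G$-space. Equivalently, there is an $H$-invariant mean on the space $\Cru(G)$ of bounded continuous functions on which left translation is norm continuous \cite{CM}. In that case, $H$ is also relatively amenable in every open subgroup $M$ containing it. Indeed, a choice of representatives for $M \bs G$ gives an $M$-equivariant unital positive map $\Cru(M) \to \Cru(G)$.

Following Caprace and Monod, we write $\cX$ for the class of groups all of whose relatively amenable subgroups are amenable. We use the following results from the introduction of \cite{CM}.
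\begin{itemize}
\item $\cX$ contains all discrete groups and is closed under directed unions of open subgroups.
\item If $N \leq G$ is closed, normal and amenable with $G/N \in \cX$, then $G \in \cX$.
\item If $N \leq G$ is open and normal with $N \in \cX$, then $G \in \cX$.
\item If $G \in \cX$, then Chabauty limits of amenable closed subgroups of $G$ are amenable.
\end{itemize}
In particular, regionally SIN groups belong to $\cX$.

\subsection{Confined subgroups and the Furstenberg boundary}

Let $Q \subset G \setminus \{e\}$ be compact. A subgroup $H \leq G$ is \emph{$Q$-confined} if $gHg^{-1} \cap Q \neq \emptyset$ for all $g \in G$. In the compact Chabauty space of closed subgroups, meeting a given compact set is a closed condition and meeting a given open set is an open condition. A closed subgroup fails to be confined if and only if a net of its conjugates converges to $\{e\}$.

A $G$-boundary is a minimal strongly proximal compact $G$-space, and $\fb G$ is the universal one. Every non-empty compact convex $G$-space receives a $G$-map from $\fb G$, so the stabilisers of points of $\fb G$ are relatively amenable. The stabiliser map $x \mapsto G_x$ is continuous on $\fb G$ by \cite[Corollary 1.3]{LT}.

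\begin{lemma}\label{lem:boundary}
Let $G$ be a locally compact group.
\begin{itemize}
\item[(i)] If $G$ has a $Q$-confined amenable closed subgroup, then $G_x \cap Q \neq \emptyset$ for every point $x$ of every $G$-boundary.
\item[(ii)] If $G \in \cX$ has no confined amenable closed subgroup, then $G$ acts freely on $\fb G$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The subgroup $H$ in question fixes a probability measure $\nu$ on the boundary. Choose a net with $g_i \nu \to \delta_x$, and elements $q_i \in g_i H g_i^{-1} \cap Q$. Since $q_i$ fixes $g_i\nu$, any cluster point of $(q_i)$ fixes $x$.

(ii) Stabilisers are amenable, hence not confined. By continuity of the stabiliser map, the set of points with trivial stabiliser is non-empty and closed. It is invariant, so it equals $\fb G$.
\end{proof}

\section{Non-simplicity of the group C*-algebra}

\subsection{Cocompact subgroups}

Theorem \ref{thm:A}(i) is the special case of the next statement in which $\sigma$ is the trivial representation.

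\begin{proposition}
Let $G$ be a non-trivial locally compact group and $H \leq G$ a cocompact closed subgroup. Assume that $H$ has a non-zero tempered representation $\sigma$ such that $\sigma(\Cred(H))$ consists of compact operators. Then $\Cred(G)$ is not simple.
\end{proposition}
\begin{proof}
Suppose that $\Cred(G)$ is simple. By \cite[Theorem A]{R1}, $G$ is totally disconnected, so it has a compact open subgroup $K$. The representation $\pi = \Ind_H^G \sigma$ is tempered and hence faithful on $\Cred(G)$. Its space of $K$-fixed vectors is the direct sum, over the finitely many double cosets $KgH$, of the spaces of $(H \cap g^{-1}Kg)$-fixed vectors of $\sigma$. Each summand is the range of a compact projection. Hence $p_K \Cred(G) p_K$ is finite dimensional. So $K \bs G / K$ is finite and $G$ is compact. But then the trivial representation is tempered, hence faithful, and $G$ is trivial.
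\end{proof}

\subsection{Confined subgroups of regionally SIN groups}

For a discrete group $\Gamma$, the algebra $\cont(\fb \Gamma)$ is injective among $\Gamma$-operator systems, and the identity is its only equivariant unital completely positive self-map \cite{KK}. We refer to the latter property as rigidity.

\begin{lemma}\label{lem:count}
Let $\Gamma$ be a discrete group, $F \leq \Gamma$ a finite subgroup, and $S$ a finite set of non-trivial cosets of $F$ in its normaliser. Let $\Gamma$ act on a set $Z$ with amenable stabilisers, and assume that the permutation representation $\pi$ on $\ell^2(Z)$ weakly contains $\lambda_\Gamma$. Let $k \geq 1$. If $\Gamma_z$ meets at least $k$ members of $S$ for each $z \in Z$, then $\Gamma_y$ meets at least $k+1$ members of $S$ for each $y \in \fb \Gamma$.
\end{lemma}
\begin{proof}
The canonical trace $\tau$ is a state on the \Cstar-algebra generated by $\pi(\Gamma)$. By injectivity it extends to an equivariant unital completely positive map $\Phi: \mathcal B(\ell^2(Z)) \to \cont(\fb \Gamma)$. Since the stabilisers are amenable, there is an equivariant map $z \mapsto \nu_z$ from $Z$ to the probability measures on $\fb \Gamma$. It defines $\theta: \cont(\fb \Gamma) \to \ell^\infty(Z)$ by $\theta(f)(z) = \nu_z(f)$. Rigidity gives $\Phi \circ \theta = \mathrm{id}$.

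Fix $y \in \fb\Gamma$ and put $\omega = \mathrm{ev}_y \circ \Phi$. If $\gamma y \neq y$, choose a continuous function $f \geq 0$ with $f(y) = 1$ and $f + \gamma f \leq 1$. Then $\nu_z(f) \leq 1/2$ for all $z$ in the fixed point set $Z^\gamma$. Hence
\[
1 = \omega(\theta(f)) \leq 1 - \tfrac12 \omega(1_{Z^\gamma}),
\]
and $\omega(1_{Z^\gamma}) = 0$. Let $T \subset \Gamma$ be the union of the cosets in $S$. Since $T$ is finite, the set $A = \{z \in Z \mid \Gamma_z \cap T \subset \Gamma_y\}$ satisfies $\omega(1_A) = 1$. In particular $A \neq \emptyset$, so $\Gamma_y$ meets at least $k$ members of $S$.

Suppose that it meets exactly $k$. Then $\Gamma_z$ and $\Gamma_y$ meet the same members of $S$ for every $z \in A$. Pick $s \in \Gamma_y \cap T$ and put $p = p_{F \cap \Gamma_y}$ and $b = p(1 - u_s)$. We have $b \neq 0$, because $s \notin F$. For $z \in A$, there is $r \in \Gamma_z \cap Fs$. Since $r \in \Gamma_y$, we get $rs^{-1} \in F \cap \Gamma_y$ and $p u_r = p u_s$. So $\pi(b) \delta_z = 0$. Thus $\pi(b) 1_A = 0$, which gives $\tau(b^*b) = \omega(\pi(b^*b)) = 0$. This contradicts faithfulness of $\tau$.
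\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
Suppose that $G$ is \Cstar-simple and has a $Q$-confined amenable closed subgroup. Choose a compactly generated open subgroup $M_0 \supset Q$ and a compact open normal subgroup $U \leq M_0$ disjoint from $Q$. Let $S$ be the finite set of cosets $qU$ with $q \in Q$. For a closed subgroup $H \leq G$, let $c(H)$ be the number of members of $S$ that meet $H$. The function $c$ is continuous on the Chabauty space.

Let $k$ be the largest integer for which some amenable closed subgroup $H$ satisfies $c(gHg^{-1}) \geq k$ for all $g \in G$, and fix such an $H$. Then $k \geq 1$. By simplicity, $\Ltwo(G/H)$ weakly contains $\lambda_G$.

Let $M \geq M_0$ be a compactly generated open subgroup. Choose a compact open normal subgroup $N \leq M$ contained in $U$, and put $\Gamma = M/N$ and $Z = N \bs G / H$. Each $N$-orbit in $G/H$ is compact and open. It supports a unique non-negative $N$-fixed unit vector, and $M$ permutes these vectors. So the $N$-fixed vectors in $\Ltwo(G/H)$ form the permutation representation of $\Gamma$ on $\ell^2(Z)$. The $N$-fixed vectors in $\Ltwo(G)$ form a multiple of $\lambda_\Gamma$. Restricting to $M$ and cutting down by $p_N$, we see that $\ell^2(Z)$ weakly contains $\lambda_\Gamma$.

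The stabilisers of points of $Z$ are the images in $\Gamma$ of the amenable groups $gHg^{-1} \cap M$. So Lemma \ref{lem:count} applies with $F = U/N$. Let $R_M \leq M$ be the preimage of the stabiliser of some point of $\fb \Gamma$. It is amenable, and $c(m R_M m^{-1}) \geq k+1$ for all $m \in M$.

The groups $M$ form a directed set with union $G$. Let $R$ be a cluster point of the net $(R_M)$. It is amenable because $G \in \cX$, and $c(gRg^{-1}) \geq k+1$ for all $g \in G$ by continuity. This contradicts the choice of $k$.

The last sentence of Theorem \ref{thm:A} now follows from Lemma \ref{lem:boundary}(ii).
\end{proof}

\section{A C*-simple group with a confined compact open subgroup}

In this section we prove Theorem \ref{thm:B}. All groups are totally disconnected, locally compact and second countable.

\subsection{Saturated pairs}

\begin{definition}
Let $Q$ be a compact subset of $L \setminus \{e\}$, where $L$ is a group.
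\begin{itemize}
\item A subgroup $D \leq L$ is \emph{$Q$-good} if it is compact, $Q$-confined, and $d^2 = e$ for all $d \in D$.
\item $\cC(L,Q)$ is the countable set of compact open subgroups of $L$ that contain a $Q$-good subgroup.
\item $(L,Q)$ is \emph{saturated} if every non-zero representation of $L$ has a non-zero vector fixed by some $Q$-good subgroup.
\end{itemize}
\end{definition}

Good subgroups are abelian, and their characters take values in $\{\pm 1\}$. Our starting point is the group $V = (\ZZ/2\ZZ)^2$. Every character of $V$ has non-trivial kernel, so $(V, V \setminus \{e\})$ is saturated.

\begin{lemma}\label{lem:full}
If $(L,Q)$ is saturated, then the projections $p_C$ with $C \in \cC(L,Q)$ generate $\Cred(L)$ as an ideal. Moreover, for every non-zero ideal $J$ there is $C \in \cC(L,Q)$ with $p_C J p_C \neq 0$.
\end{lemma}
\begin{proof}
Let $\pi$ be a non-zero representation of $L$, and let $D$ be $Q$-good with $\pi(p_D) \neq 0$. Then $D$ fixes a non-zero smooth vector. The stabiliser of this vector contains a compact open subgroup $C \geq D$, and $\pi(p_C) \neq 0$. This proves the first claim. If $p_C J p_C = 0$ for all $C \in \cC(L,Q)$, then the annihilator of $J$ is an ideal containing all these projections. So $J = 0$.
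\end{proof}

\subsection{The extension step}\label{sec:step}

Fix a pair $(L,Q)$, a subgroup $C \in \cC(L,Q)$ and a $Q$-good subgroup $D_0 \leq C$. Put
\[
\Omega = L/C, \qquad o = C \in \Omega, \qquad \ZZ^* = \ZZ \setminus \{0\}, \qquad I = (\Omega \setminus \{o\}) \times \ZZ^*.
\]
The group $L$ acts on $\Omega \times \ZZ^*$ through the first factor, with open stabilisers, and $C$ preserves $I$. All powers of groups below are unrestricted direct products.

\textit{An iterated wreath product}. Put $B^{[0]} = \{e\}$ and $B^{[k+1]} = (B^{[k]})^I \rtimes C$. The map $B^{[1]} \to B^{[0]}$ inductively induces surjections $B^{[k+1]} \to B^{[k]}$. The inverse limit $B$ is a profinite group with
\[
B = B^I \rtimes C.
\]
The kernels $B(k)$ of the maps $B \to B^{[k]}$ satisfy $B(k+1) = B(k)^I$. They decrease to $\{e\}$, so every open subgroup of $B$ contains one of them.

\textit{The amalgam}. Put
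\[
W = B^{\Omega \times \ZZ^*}, \qquad P = W \rtimes L, \qquad E = W \rtimes C,
\]
and let $\rho: P \to L$ be the projection. We regard $B = B^I \rtimes C$ as a subgroup of $E$, and we put $B^* = B^{\{o\} \times \ZZ^*} \leq W$. Since $C$ fixes $o$, we have $E = B \times B^*$. We thus identify $E$ with $B^\ZZ$: coordinate $0$ is $B$, and coordinate $i \neq 0$ is the coordinate $(o,i)$ of $W$. Let $t$ generate an infinite cyclic group acting on $B^\ZZ$ by moving coordinate $i$ to coordinate $i+1$. Define
\[
L' = P *_E (E \rtimes \langle t \rangle), \qquad Q' = \rho^{-1}(Q).
\]
As $E$ is open in both factors, $L'$ has a unique group topology for which $E$ is a compact open subgroup with its given topology \cite[Section 8.B]{CH}. It is second countable. The set $Q'$ is compact and does not contain $e$.

\textit{Conjugation formulae}. Let $s = lt^i$ with $l \in L$ and $i \in \ZZ^*$. By construction, conjugation by $s$ maps $B$ identically onto the coordinate $(lo,i)$ of $W$. Moreover,
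\begin{equation}\label{eq:conj}
s^{-1} w s \in w(lo,i) \, B^* \qquad \text{for all } w \in W,
\end{equation}
where the entry $w(lo,i)$ is viewed in $B \leq E$. Indeed, this entry is coordinate $i$ of $l^{-1}wl \in E$, and conjugation by $t^{-i}$ moves it to coordinate $0$.

Let $\cS = \{lt^i \mid l \in L \setminus C, \ i \in \ZZ^*\}$, and let $\cS^k$ be the set of products of $k$ elements of $\cS$, with $\cS^0 = \{e\}$. The normal form for amalgams gives
\begin{equation}\label{eq:normal}
L' = \bigcup_{j \in \ZZ, \ k \geq 0} t^j \cS^k P.
\end{equation}
Let $\delta: B \to B^I \leq B$ be the diagonal homomorphism. For $lt^i \in \cS$ we have $(lo,i) \in I$. So induction on $k$, using \eqref{eq:conj} for the second inclusion, yields
\begin{equation}\label{eq:depth}
g B g^{-1} \subset B(k) \quad \text{and} \quad g^{-1} \, \delta^k(b) B^* \, g \subset b B^* \qquad \text{for all } g \in \cS^k, \ b \in B.
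\end{equation}

\textit{Good subgroups of $L'$}. Let $\Delta \leq B$ be the closed subgroup generated by the groups $\delta^k(D_0)$, $k \geq 0$. These groups commute with each other, because $C$ commutes with $\delta(B)$. So every element of $\Delta$ squares to $e$. Let $\Delta_W \leq W$ be the group of constant $\Delta$-valued functions. It commutes with $L$.

\begin{lemma}\label{lem:good}
The following subgroups of $L'$ are $Q'$-good.
\begin{itemize}
\item[(i)] $\Delta_W \times D$, for every $Q$-good subgroup $D \leq L$.
\item[(ii)] The kernel of a character $\chi = (\chi_i)_{i \in \ZZ}$ of $\Delta^\ZZ \leq E$, provided that the number of non-trivial $\chi_i$ is different from $1$.
\end{itemize}
In particular, $\rho^{-1}(C_1) \in \cC(L',Q')$ for all $C_1 \in \cC(L,Q)$.
\end{lemma}
\begin{proof}
Only confinement needs proof. A subgroup $D' \leq L'$ is $Q'$-confined if every coset in $L'/P$ has a representative $h$ for which $\rho(h^{-1}D'h \cap P)$ is $Q$-confined in $L$.

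(i) By \eqref{eq:normal}, we may take $h = e$ or $h = lt^i g$ with $l \in L$, $i \in \ZZ^*$ and $g \in \cS^k$. For $h = e$, the image under $\rho$ is $D$. In the other case, let $d \in D_0$ and let $w \in \Delta_W$ be the constant function with value $\delta^k(d)$. By \eqref{eq:conj} and \eqref{eq:depth} we have $h^{-1}wh \in dB^* \subset dW$. So the image contains $D_0$.

(ii) Take $h = t^j g$ with $g \in \cS^k$, and let $d \in D_0$. Put $x = t^j \delta^k(d) t^{-j} \in \Delta^\ZZ$. Either $\chi$ is trivial, or $\chi_i$ is non-trivial for some $i \neq j$. In both cases there is $y \in \Delta^\ZZ$ with trivial $j$-th coordinate and $\chi(y) = \chi(x)$. Then $xy \in \ker \chi$ and $t^{-j} xy t^j \in \delta^k(d) B^*$. By \eqref{eq:depth}, we get $h^{-1} xy h \in dB^*$. Again the image contains $D_0$.
\end{proof}

\begin{proposition}\label{prop:saturated}
If $(L,Q)$ is saturated, then so is $(L',Q')$.
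\end{proposition}
\begin{proof}
Let $\pi$ be a representation of $L'$ in which no $Q'$-good subgroup fixes a non-zero vector. We show that $\pi$ is zero.

Decompose $\pi$ into eigenspaces of the compact abelian group $\Delta^\ZZ$. By Lemma \ref{lem:good}(ii), every character that occurs is non-trivial on exactly one coordinate. So it is non-trivial on coordinate $0$ if and only if it is trivial on all the others. This means that
\begin{equation}\label{eq:one}
1 - \pi(p_\Delta) = \pi(p_{\Delta^{\{o\} \times \ZZ^*}}).
\end{equation}
Next, the space of vectors fixed by $\Delta^{\Omega \times \ZZ^*} \leq W$ is $L$-invariant. If it were non-zero, saturation of $(L,Q)$ would provide a non-zero vector in it fixed by a $Q$-good subgroup $D$. This vector would be fixed by $\Delta_W \times D$, contrary to Lemma \ref{lem:good}(i). Together with \eqref{eq:one}, this gives
\[
(1 - \pi(p_\Delta)) \, \pi(p_{\Delta^I}) = \pi(p_{\Delta^{\Omega \times \ZZ^*}}) = 0.
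\]
So every $\Delta^I$-fixed vector is $\Delta$-fixed.

The group $\Delta^I$ is topologically generated by the subgroups $s \Delta s^{-1}$ with $s \in \cS$. Hence a vector fixed by all of these is fixed by $\Delta$. Applying this to translates of the vector and inducting on $k$, we find that a vector fixed by $g \Delta g^{-1}$ for all $g \in \cS^k$ is fixed by $\Delta$. By \eqref{eq:depth}, these conjugates lie in $B(k)$. Every smooth vector is fixed by some $B(k)$, hence by $\Delta$.

So $\Delta$ acts trivially. Then its conjugates by powers of $t$ act trivially, and so does $\Delta^\ZZ$. This group is $Q'$-good by Lemma \ref{lem:good}(ii), so $\pi$ is zero.
\end{proof}

The next statement is an instance of Powers' averaging argument \cite{Pow}.

\begin{proposition}\label{prop:powers}
If an ideal of $\Cred(L')$ contains a non-zero element of $p_E \Cred(P) p_E$, then it contains $p_E$.
\end{proposition}
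\begin{proof}
We may assume that the element $a$ in question is positive. Let $\tau$ be the vector state of the normalised function $1_E \in \Ltwo(L')$. It is faithful on $p_E \Cred(L') p_E$, because the right translates of $1_E$ span a dense subspace of $p_E \Ltwo(L')$. So $\tau(a) > 0$. The element $b = a - \tau(a) p_E$ is a norm limit of compactly supported $E$-bi-invariant functions with support in $P \setminus E$.

Let $Y \subset L'$ be the set of elements whose reduced form begins with a letter in $P \setminus E$, and let $q$ be multiplication by $1_Y$. We have $(P \setminus E)(L' \setminus Y) \subset Y$, so $(1-q)b(1-q) = 0$. The sets $t^iY$ are pairwise disjoint, so the projections $q_i = u_t^i q u_t^{-i}$ are pairwise orthogonal. The elements $b_i = u_t^i b u_t^{-i}$ satisfy $b_i = q_i b_i + (1-q_i) b_i q_i$. Hence $\|b_1 + \dots + b_n\| \leq 2 \sqrt n \, \|b\|$. Since $t$ normalises $E$, we obtain
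\[
\Big\| \frac1n \sum_{i=1}^n u_t^i a u_t^{-i} - \tau(a) p_E \Big\| \leq \frac{2\|b\|}{\sqrt n}.
\]
So $p_E$ belongs to the ideal.
\end{proof}

\begin{lemma}\label{lem:permanence}
If $L$ is unimodular, then so is $L'$. If $L \in \cX$, then $L' \in \cX$.
\end{lemma}
\begin{proof}
The open subgroups $P$ and $E \rtimes \langle t \rangle$ generate $L'$. They are extensions of $L$ and $\ZZ$ by compact normal subgroups. The first claim follows, and so does $P \in \cX$ when $L \in \cX$.

Let $H \leq L'$ be relatively amenable. It preserves a mean on $\ell^\infty(L'/E) \subset \Cru(L')$, that is, on the edge set of the Bass--Serre tree. So it contains no non-abelian free group acting freely on the tree. By \cite{PV}, it follows that $H$ fixes a vertex, an end or a pair of ends.

Edge stabilisers are compact. So the stabiliser of an end has an open normal subgroup which is an increasing union of compact groups, with cyclic quotient. Therefore the stabilisers of ends and of pairs of ends are amenable. So is the vertex group $E \rtimes \langle t \rangle$. In the remaining case we may assume $H \leq P$. Then $H$ is relatively amenable in $P \in \cX$, hence amenable.
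\end{proof}

\subsection{Passing to the limit}

Start with $(L_0, Q_0) = (V, V \setminus \{e\})$. Given $(L_n, Q_n)$, choose $C_n \in \cC(L_n,Q_n)$ and apply Section \ref{sec:step}. We obtain a pair $(L_{n+1}, Q_{n+1})$, open subgroups $E_n \leq P_n = W_n \rtimes L_n$ of $L_{n+1}$, and a projection $\rho_n: P_n \to L_n$. All these pairs are saturated by Proposition \ref{prop:saturated}. By Lemma \ref{lem:good}, the iterated preimage in $L_n$ of a member of $\cC(L_m,Q_m)$, $m \leq n$, belongs to $\cC(L_n,Q_n)$. We make our choices so that the following holds.
\begin{itemize}
\item[$(*)$] For every $m$ and every $C \in \cC(L_m,Q_m)$, the group $C_n$ is the iterated preimage of $C$ for infinitely many $n \geq m$.
\end{itemize}
To do so, fix a sequence $(m_n,j_n)$ with $m_n \leq n$ that takes each value in $\NN \times \NN$ infinitely often. Enumerate $\cC(L_m,Q_m)$, allowing repetitions, as soon as $L_m$ has been constructed. Then let $C_n$ be the iterated preimage of the $j_n$-th member of $\cC(L_{m_n},Q_{m_n})$.

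Define the inverse limits
\[
G_n = \{ (x_m)_{m \geq n} \mid x_m \in L_m, \ x_{m+1} \in P_m \text{ and } \rho_m(x_{m+1}) = x_m \text{ for all } m \geq n \}.
\]
The projection $G_n \to L_n$ is a quotient map. Its kernel $U_n$ is compact, since all $W_m$ are. Forgetting $x_n$ identifies $G_n$ with the open subgroup of $G_{n+1}$ which is the preimage of $P_n$. Under this identification, the groups $U_n$ decrease to $\{e\}$. Let
\[
G = \bigcup_{n \geq 0} G_n,
\]
with the topology in which each $G_n$ is open. This is a totally disconnected locally compact second countable group. By Lemma \ref{lem:permanence}, each $G_n$ is unimodular and belongs to $\cX$. So the same holds for $G$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
\textit{Simplicity}. Put $\cA_n = p_{U_n} \Cred(G_n) \cong \Cred(L_n)$. We have $\cA_n \subset \cA_{n+1}$, and this inclusion corresponds to $p_{W_n} \Cred(P_n) \subset \Cred(L_{n+1})$. Every locally constant compactly supported function on $G$ lies in some $\cA_n$. So $\bigcup_n \cA_n$ is dense in $\Cred(G)$. Let $\cC$ be the set of preimages in $G_n$ of members of $\cC(L_n,Q_n)$, for all $n \geq 0$. These are compact open subgroups of $G$.

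Let $J \subset \Cred(G)$ be a non-zero ideal. We claim that
\begin{equation}\label{eq:claim}
C \in \cC \ \text{ and } \ p_C (J \cap \cA_m) p_C \neq 0 \text{ for some } m \quad \Longrightarrow \quad p_C \in J.
\end{equation}
By $(*)$, there is $n \geq m$ such that $C$ is the preimage of $C_n$. Under $\cA_{n+1} \cong \Cred(L_{n+1})$, the projection $p_C$ corresponds to $p_{E_n}$ and $p_C \cA_n p_C$ corresponds to $p_{E_n} \Cred(P_n) p_{E_n}$. So Proposition \ref{prop:powers}, applied to $J \cap \cA_{n+1}$, proves \eqref{eq:claim}.

By density, $J \cap \cA_m \neq 0$ for some $m$. Lemma \ref{lem:full} and \eqref{eq:claim} give $C \in \cC$ with $p_C \in J$. For any $C' \in \cC$, the element $p_{C'} p_C p_{C'}$ is non-zero, being a convolution of non-zero non-negative functions. So $p_{C'} \in J$ by \eqref{eq:claim}. Now Lemma \ref{lem:full} shows that $J$ contains every $\cA_n$. Hence $\Cred(G)$ is simple.

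\textit{Confinement}. The group $K = G_0$ is compact and open. Its normal subgroup $U = U_0$ is open, with $K/U = V$. Put $Q = K \setminus U$. For each $n$, the sets $K$ and $Q$ are the full preimages in $G_n$ of a member of $\cC(L_n,Q_n)$ and of $Q_n$, respectively. So $gKg^{-1} \cap Q \neq \emptyset$ for all $g \in G_n$. Hence $K$ is $Q$-confined. By Lemma \ref{lem:boundary}(i), the stabiliser of every point of every $G$-boundary meets $Q$.

\textit{The crossed product}. Write $X = \fb G$. The three closed $K$-invariant sets $\{x \in X \mid G_x \cap vU \neq \emptyset\}$, for $vU \in K/U$ non-trivial, cover $X$. So for some $v \in Q$ the corresponding set has non-empty interior $O$. Choose a non-zero $K$-invariant function $f \in \cont(X)$ supported in $O$, and put $U' = U \cup vU$. Then $z = f (p_U - p_{U'})$ is a non-zero element of $\cont(X) \rtimes_r G$.

Fix $x \in X$. Its stabiliser is amenable, because $G \in \cX$. So the covariant representation on $\Ltwo(G/G_x)$, induced from evaluation at $x$ and the trivial representation of $G_x$, factors through the reduced crossed product. We show that it annihilates $z$. The $K$-orbits in $G/G_x$ are open. On the orbit of $gG_x$ with $gx \notin O$, the function $f$ acts as zero. If $gx \in O$, then $U' \subset U(K \cap G_{gx})$. As $U$ and $U'$ are normal in $K$, they then have the same orbits on $K/(K \cap G_{gx})$. So $p_U - p_{U'}$ acts as zero on the orbit of $gG_x$. We have found a non-zero representation with non-zero kernel, so $\cont(X) \rtimes_r G$ is not simple.
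\end{proof}

\begin{remark}\label{rem:raum}
The proof of \cite[Theorem 5.2]{R2} constructs a $G$-equivariant unbounded completely positive map $\Psi$ with values in $\cont(\fb G)$. It then uses that the normalised compression $\Psi_K$ by $p_K$ is equivariant for the hypergroup $K \bs G / K$. However, equivariance of $\Psi$ relates $\Psi_K$ to the compressions $\Psi_{gKg^{-1}}$ and not to itself, and we see no justification for this step. The conclusion of that theorem does hold for second countable regionally SIN groups, by Theorem \ref{thm:A} and \cite{Ari}.
\end{remark}

\section{Free boundary actions without C*-simplicity}

In this section we prove Theorem \ref{thm:C}.

\subsection{The groups}

For a discrete group $\Gamma$, put $\Lambda = \Gamma * \langle t \rangle$ with $t$ of infinite order, and
\[
\Wr(\Gamma) = A \rtimes \Lambda, \qquad A = \bigoplus_{\Lambda/\Gamma} \ZZ/2\ZZ.
\]
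The generator $f \in A$ at the trivial coset commutes with $\Gamma$. We call its conjugates the standard generators of $A$. If $\Gamma' \leq \Gamma$, then $(\Gamma' * \langle t \rangle) \cap \Gamma = \Gamma'$, and hence $\Wr(\Gamma') \leq \Wr(\Gamma)$. The construction commutes with increasing unions.

For integers $m \leq n$, put $\Gamma_{m,m} = \{e\}$ and $\Gamma_{m,n+1} = \Wr(\Gamma_{m,n})$, calling the new generators $t_n$ and $f_n$. By induction on $n$, we have $\Gamma_{m,n} \leq \Gamma_{m-1,n}$. The union $\Gamma_n = \bigcup_{m \leq n} \Gamma_{m,n}$ is generated by the $t_k$ and $f_k$ with $k < n$. It satisfies
\[
\Gamma_{n+1} = \Wr(\Gamma_n) = A_n \rtimes \Lambda_n, \qquad \Lambda_n = \Gamma_n * \langle t_n \rangle \qquad (n \in \ZZ).
\]
Now put
\[
U_n = \prod_{k \geq n} \langle f_k \rangle, \qquad G_n = \Gamma_n \times U_n,
\]
where $U_n$ carries the compact product topology. The inclusion $\Gamma_n \times \langle f_n \rangle \leq \Gamma_{n+1}$ makes $G_n$ an open subgroup of $G_{n+1}$. The union $G = \bigcup_n G_n$ is second countable, unimodular and regionally SIN.

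Shifting all indices by one defines an automorphism $\alpha$ of $G$ with $\alpha(G_n) = G_{n+1}$. The group
\[
\widetilde G = G \rtimes \langle \alpha \rangle
\]
is generated by $U_0$, $t_0$ and $\alpha$, so it is compactly generated. Both $G$ and $\widetilde G$ belong to $\cX$.

\subsection{Freeness}

\begin{proposition}\label{prop:free}
Neither $G$ nor $\widetilde G$ contains a confined amenable closed subgroup.
\end{proposition}
\begin{proof}
Let $R \leq G$ be closed and amenable, and let $Q \subset G \setminus \{e\}$ be compact. Choose $n$ with $Q \subset G_n \setminus U_n$. The quotient map $q: G_{n+1} \to \Lambda_n$ restricts on $G_n$ to the projection onto $\Gamma_n$. So $q(Q)$ is a finite subset of $\Lambda_n \setminus \{e\}$. The free product $\Lambda_n$ is \Cstar-simple \cite{PS}. Hence its amenable subgroup $q(R \cap G_{n+1})$ is not confined, by \cite{Ken} or by Theorem \ref{thm:A}(ii). So some $g \in \Lambda_n \leq G_{n+1}$ conjugates it away from $q(Q)$, and then $gRg^{-1} \cap Q = \emptyset$.

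Now suppose that $R \leq \widetilde G$ is closed, amenable and $Q$-confined. By the first part, a net of conjugates of $R \cap G$ converges to $\{e\}$. Let $R'$ be a cluster point of the corresponding conjugates of $R$. Then $R'$ is $Q$-confined, and $R' \cap G = \{e\}$ because $G$ is open.

Choose $J$ such that $Q$ lies in the conjugation invariant set $\bigcup_{|j| \leq J} G\alpha^j$. This set contains only finitely many elements of $R'$. Choose $n$ so large that these elements and $Q$ lie in $\bigcup_{|j| \leq J} G_n \alpha^j$, and put $m = n + J$. Each of these elements, other than $e$, has the form $g\alpha^j$ with $g \in G_n$ and $0 < |j| \leq J$. We have
\[
t_m \, g \alpha^j \, t_m^{-1} = t_m \, g \, t_{m+j}^{-1} \, \alpha^j.
\]
For $r = \max\{m, m+j\}$, exactly one of the three factors $t_m$, $g$, $t_{m+j}^{-1}$ lies outside $G_r$. So their product is not in $G_n$. Hence $t_m R' t_m^{-1} \cap Q = \emptyset$, a contradiction.
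\end{proof}

\subsection{A tempered representation without fixed vectors}

Let $N_n \leq \Gamma_n$ be generated by the groups $A_k$ with $k < n$. It is an increasing union of iterated semidirect products of abelian groups, and $N_{n+1} = A_n \rtimes N_n$. So
\[
H = \bigcup_n N_n \times U_n
\]
is an open amenable subgroup of $G$. Let $\varepsilon_k$ be the character of $A_k$ that equals $1$ on $f_k$ and $-1$ on every other standard generator. It is invariant under $\Gamma_k$, hence under $N_k$. So the $\varepsilon_k$ with $k < n$ combine to a character of $N_n$, which we extend trivially over $U_n$. These characters are compatible, since $\varepsilon_n(f_n) = 1$. They define a continuous character $\chi: H \to \{\pm 1\}$.

Consider the compact open subgroups
\[
K_n = \langle f_{n-1}, \ t_{n-1} f_{n-1} t_{n-1}^{-1} \rangle \times U_n .
\]
They satisfy $\alpha(K_n) = K_{n+1}$.

\begin{lemma}\label{lem:sign}
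For every $g \in \widetilde G$, the character $\chi$ is non-trivial on $H \cap gK_0g^{-1}$.
\end{lemma}
\begin{proof}
It suffices to show that $\chi$ is non-trivial on $H \cap gK_ng^{-1}$ for all $n \in \ZZ$ and $g \in G$. This property is unchanged when $g$ is multiplied on the left by an element of $H$. We fix $n$ and prove it for $g \in G_m$ by induction on $m \geq n$.

If $g \in G_n$, then $gK_ng^{-1}$ contains two distinct standard generators of $A_{n-1}$. On at least one of them, $\chi$ takes the value $-1$.

Let $g \in G_{m+1}$. Since $A_m \times U_{m+1} \leq H$, we may assume $g \in \Lambda_m$. If $g \in \Gamma_m$, the induction hypothesis applies. Otherwise, $g f_m g^{-1}$ is a standard generator of $A_m$ different from $f_m$, so $\chi(g f_m g^{-1}) = -1$. As $f_m \in U_n \leq K_n$, this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $M$ be either $G$ or $\widetilde G$. By Proposition \ref{prop:free} and Lemma \ref{lem:boundary}(ii), $M$ has no confined amenable closed subgroup and acts freely on $\fb M$.

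The representation $\Ind_H^M \chi$ is tempered, because $H$ is amenable. We realise it by right translation on functions $\xi$ on $M$ that satisfy $\xi(hg) = \chi(h)\xi(g)$ for $h \in H$ and are square summable over $H \bs M$. Suppose that $\xi$ is fixed by $K_0$. Given $g \in M$, Lemma \ref{lem:sign} provides $k \in K_0$ with $gkg^{-1} \in H$ and $\chi(gkg^{-1}) = -1$. Then
\[
\xi(g) = \xi(gk) = \chi(gkg^{-1}) \, \xi(g) = -\xi(g).
\]
So $\xi = 0$. Thus the non-zero projection $p_{K_0} \in \Cred(M)$ lies in the kernel of a non-zero tempered representation, and $\Cred(M)$ is not simple.
\end{proof}

\begin{remark}
For both groups $M$ above, $\cont(\fb M) \rtimes_r M$ is simple by \cite{Ari}. Together with Theorem \ref{thm:B}, this shows that simplicity of the reduced group \Cstar-algebra and simplicity of the boundary crossed product are independent of each other, already among unimodular totally disconnected second countable groups.
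\end{remark}

\end{document}
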